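\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmX}{Theorem X}
\newtheorem*{corY}{Corollary Y}
\newtheorem*{thmZ}{Theorem Z}

\newcommand{\R}{\mathsf{R}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Hir}{\mathsf{H}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Resolution of singularities and products}
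\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Functorial resolution of singularities commutes with the product of two varieties when one of them is smooth. The standard algorithms lose this property when both are singular. We construct, over every field of characteristic zero, a projective resolution which commutes with all smooth morphisms and with all products. The proof has two parts. One is an exchange theorem, which connects any two local decompositions into indecomposable factors by changing one projection at a time. The other is a canonical extension across the locus where no decomposition exists. We also show that such a resolution cannot in general be obtained by blowing up smooth centres, and cannot in general have a normal crossings exceptional divisor. As an application, every locally trivial morphism of singular varieties lifts to a smooth morphism of their resolutions.
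\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Overview}
Every variety $X$ in characteristic zero has a resolution of singularities \cite{Hironaka}, and usually has many. One would like to select a resolution $\R(X)\to X$ for each $X$ in a way that respects the basic operations on varieties. Two operations carry resolutions to resolutions, and each suggests a requirement.
\begin{enumerate}[(i)]
\item \textbf{Smooth pullback:} for a smooth morphism $X'\to X$, the selected resolution of $X'$ should be $X'\times_X\R(X)$.
\item \textbf{Products:} the selected resolution of $X\times Y$ should be $\R(X)\times\R(Y)$.
\end{enumerate}

\noindent The first requirement is met by the algorithms of Villamayor, Bierstone--Milman, W\l odarczyk, Koll\'ar and Temkin \cite{Villamayor,BM,Wlodarczyk,Kollar,Temkin}. It implies the second when one of the factors is smooth. Whether both can be met in general is a folklore problem. It belongs to a circle of questions on cartesian products of singularities promoted by Hauser: see for instance \cite{HauserSchicho}.

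The second requirement cannot simply be imposed by definition. A variety may be a product near some points and not near others. Where it is a product, it is usually one in infinitely many ways, and monodromy may permute the factors. By the first requirement, each of these local decompositions dictates the resolution near the point in question. We prove that their demands are consistent and can be met globally.

\subsection{Main results}
Let $X$ be a reduced separated scheme of finite type over a field of characteristic zero. A \textbf{resolution} of $X$ is a projective birational morphism from a smooth scheme, which is an isomorphism over the smooth locus of $X$. A \textbf{functorial resolution} assigns a resolution $\R(X)\to X$ to every such $X$, so that $\R(X')\cong X'\times_X\R(X)$ over $X'$ for every smooth morphism $X'\to X$. It is \textbf{multiplicative} if
\[
\R(X\times Y)\cong\R(X)\times\R(Y)
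\]
over $X\times Y$, for all $X$ and $Y$. An isomorphism between two resolutions of a scheme is unique if it exists, so no coherence conditions are needed.

\begin{thmX}
Over every field of characteristic zero, there exists a multiplicative functorial resolution.
\end{thmX}

The resolution can be chosen to be the minimal one on surfaces: see Remark~\ref{rem: minimal}. Multiplicativity extends functoriality beyond smooth morphisms, and it preserves structures that other resolutions may destroy.

\begin{corY}
Let $\R$ be a multiplicative functorial resolution, and let $f\colon X\to B$ be a morphism of reduced separated schemes of finite type.
\begin{enumerate}[(i)]
\item If $f$ is \'etale locally a projection $B\times F\to B$ with $F$ reduced, then $f$ lifts uniquely to a morphism $\R(X)\to\R(B)$, and the lift is smooth.
\item If $B$ is smooth and $f$ is \'etale locally a product of flat morphisms from reduced schemes to $\Aff^1$, then $\R(X)\to B$ is flat.
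\item Let $Y$ be smooth and quasiprojective. Over the locus of disjoint pairs in $\Sym^aY\times\Sym^bY$, the pullback of $\R(\Sym^{a+b}Y)$ agrees with $\R(\Sym^aY)\times\R(\Sym^bY)$.
\end{enumerate}
\end{corY}

The last statement is the factorisation property familiar from Hilbert schemes of points on surfaces. Here it holds for smooth models in every dimension.

Classical resolutions have two further features: they are built from blowups with smooth centres, and their exceptional divisors have normal crossings. Neither can be added to Theorem~X.

\begin{thmZ}
Let $\R$ be any multiplicative functorial resolution over an algebraically closed field of characteristic zero.
\begin{enumerate}[(i)]
\item There is a normal fourfold $X$ for which $\R(X)\to X$ is not a composite of blowups whose centres have smooth support.
\item There is a normal variety $X$ of dimension at most five for which the preimage of $\Sing X$ in $\R(X)$ is not a normal crossings divisor.
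\end{enumerate}
\end{thmZ}

\subsection{Context}
The algorithms cited above begin by blowing up a centre with smooth support. So do the weighted algorithms of Abramovich--Temkin--W\l odarczyk and McQuillan \cite{ATW,McQuillan}. The proof of Theorem~Z(i) shows that this first step already rules out multiplicativity. Normalisation and the Nash blowup do commute with products, so iterating them was a natural candidate for Theorem~X. However, Castillo, Duarte, Leyton-\'Alvarez and Liendo have shown that the iteration need not terminate \cite{CDLL}.

Product decompositions of singular germs were studied by Ephraim \cite{Ephraim} and by Hauser and M\"uller \cite{HauserMuller}, who proved cancellation and uniqueness theorems for the factors. Section~\ref{sec: germs} belongs to this line of work, and its method is the classical one of Fitting and Krull--Schmidt. We give full proofs there because we need to work in the \'etale topology, and to control the projections as well as the isomorphism classes of the factors. The use of disjoint unions to synchronise an algorithm on different varieties is taken from \cite{Temkin}. The mechanism behind Theorem~Z(ii) is the well-known obstruction coming from the pinch point: see \cite{KollarSemi}.

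\subsection{Future work}
The obstruction in Theorem~Z(ii) comes from a ramified double cover. It is natural to ask whether normal crossings can be recovered if the resolution is allowed to be a Deligne--Mumford stack. Recent work on resolution up to normal crossings should be relevant \cite{AT}. Another question is effectivity. Our construction uses the locus where a variety is locally a product, and we do not give an algorithm that computes this locus.

\subsection{Strategy}
We argue by induction on dimension. The points at which $X$ is \'etale locally a nontrivial product form an open set $U$. Over each product chart, the resolution is prescribed by the factors. The main task is to show that the prescriptions agree on overlaps.

After refining, two charts are connected by a chain in which each link changes a single projection. The remaining projections then exhibit the chart as a family over a reduced base. On each fibre the two prescriptions agree by functoriality in lower dimension, and flatness spreads the agreement to the total space.

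The resolution of $U$ must then be extended over $X$ without making choices. For this we carry through the induction a sequence of blowups, each labelled by the time at which it occurs. The labels tell us how to interleave the sequences of different factors. We extend the sequence over $X$ by taking closures of its centres, and finish with a classical algorithm, which does nothing over $U$.

\subsection*{Conventions and notation}
Schemes are separated and of finite type over a field $k$ of characteristic zero. The field is algebraically closed except in Sections~\ref{sec: conclusion} and~\ref{sec: families}. A \textbf{normal variety} is a normal equidimensional scheme, not necessarily connected.

\section{Blowup essentials}\label{sec: towers}

\noindent We fix a language for labelled sequences of blowups, and express the classical resolution theorem in it.

\subsection{Towers}
Let $A$ be a totally ordered set.

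\begin{definition}
A \textbf{tower} on a reduced scheme $X$, with labels in $A$, is a finite sequence of blowups starting from $X$, together with a strictly increasing labelling of its steps by elements of $A$. The centres are nonempty nowhere dense closed subschemes. The last scheme in the sequence is the \textbf{top} of the tower.
\end{definition}

The empty sequence is allowed. All schemes in a tower are reduced and birational to $X$. We regard an unused label as a blowup with empty centre. Thus for every $\alpha\in A$, a tower provides a \textbf{model} $X_\alpha$, which is the result of the steps with label less than $\alpha$, and an ideal $I_\alpha$ on $X_\alpha$. All but finitely many $I_\alpha$ are the unit ideal. Two towers are equal when their ideals agree, label by label.

\subsection{Operations}\label{sec: operations}
We use four operations on towers.

\smallskip
\noindent\textbf{Pullback.} Blowups commute with flat base change \cite[Tag 0805]{Stacks}. A tower $\T$ on $X$ therefore pulls back along a flat morphism $f\colon X'\to X$ of reduced schemes. The tower $f^*\T$ has models $X'\times_XX_\alpha$.

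\smallskip
\noindent\textbf{Descent.} Let $\{W_i\to X\}$ be a finite \'etale cover. Towers on the $W_i$ whose pullbacks agree on every $W_i\times_XW_j$ come from a unique tower on $X$. Indeed, only finitely many labels occur, and we descend the ideals in order. In particular, equality of towers can be checked on an \'etale neighbourhood of each closed point.

\smallskip
\noindent\textbf{Closure.} Let $\T$ be a tower on an open subscheme $U\subseteq X$. Its closure $\overline{\T}$ is the tower on $X$ obtained by blowing up, at each step, the scheme-theoretic closure of the corresponding centre of $\T$. The labels are unchanged, and $\overline{\T}$ restricts to $\T$ over $U$. Closure commutes with \'etale pullback \cite[Tag 081I]{Stacks}.

\smallskip
\noindent\textbf{Join.} Let $\T$ and $\T'$ be towers on $X$. Their join $\T*\T'$ is defined inductively so that its model $V_\alpha$ maps to both $X_\alpha$ and $X'_\alpha$. Its ideal with label $\alpha$ is
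\[
I_\alpha\OO_{V_\alpha}\cdot I'_\alpha\OO_{V_\alpha}.
\]
Blowing up this product makes both factors invertible, so the induction continues. The join is associative and commutative, and commutes with flat pullback.

\smallskip
For towers $\T$ on $X$ and $\T'$ on $Y$, define a tower on $X\times Y$ by
\[
\T\boxtimes\T'=\pr_X^*\T*\pr_Y^*\T'.
\]

\begin{lemma}\label{lem: product tower}
The models of $\T\boxtimes\T'$ are the products $X_\alpha\times Y_\alpha$, and its top is the product of the tops.
\end{lemma}

\begin{proof}
Blowing up a product of two ideals is the same as blowing up one and then the inverse image of the other \cite[Tag 080A]{Stacks}. In our case each of these two blowups is pulled back along a projection, which is flat. The claim follows by induction on the steps.
\end{proof}

\subsection{The classical algorithm}
We use resolution of singularities only through the following statement.

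\begin{theorem}[{\cite[Theorem 1.2.1]{Temkin}}]\label{thm: classical}
One can assign to every reduced scheme $X$ a finite sequence of blowups $\Hir(X)$, with nonempty centres lying over $\Sing X$, which ends in a smooth scheme. For every regular morphism $X'\to X$, not necessarily $k$-linear, $\Hir(X')$ is obtained from the pullback of $\Hir(X)$ by omitting the blowups with empty centre.
\end{theorem}

\begin{lemma}\label{lem: labels}
The sequences $\Hir(X)$ can be labelled by a single totally ordered set $A_0$, so that $\Hir(X')=f^*\Hir(X)$ as towers for every regular morphism $f\colon X'\to X$.
\end{lemma}

\begin{proof}
Consider pairs $(X,i)$ where $i$ is a step of $\Hir(X)$. The open immersion $X\to X\sqcup X'$ identifies the steps of $\Hir(X)$, in order, with certain steps of $\Hir(X\sqcup X')$. Write $(X,i)\preceq(X',j)$ if $i$ occurs no later than $j$ in $\Hir(X\sqcup X')$. By functoriality, the comparison can equally be made in $X\sqcup X'\sqcup X''$ for any $X''$. The relation is therefore transitive.

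If $f\colon X'\to X$ is regular then so is $(f,\id)\colon X'\sqcup X\to X$. Hence each step of $\Hir(X')$ is simultaneous with the step of $\Hir(X)$ from which it is pulled back. Taking $f=\id$ shows that $(X,i)\preceq(X,j)$ exactly when $i\leq j$. So $\preceq$ is a total preorder, and we take $A_0$ to be its set of equivalence classes.
\end{proof}

\section{Geometry of product germs}\label{sec: germs}

\noindent This section is independent of resolution of singularities. Its goal is the exchange theorem, Theorem~\ref{thm: exchange}.

\subsection{Formal germs}
A \textbf{formal germ} is the formal spectrum of a complete noetherian local $k$-algebra with residue field $k$. Products are given by completed tensor products. We write $0$ for the closed point, $TX$ for the tangent space there, and $du$ for the differential of a morphism $u$. We describe morphisms by their effect on points with values in an arbitrary formal germ.

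\begin{lemma}\label{lem: inverse}
Let $u\colon X\to Y$ and $v\colon Y\to X$ be morphisms of formal germs with invertible differentials. Then both are isomorphisms.
\end{lemma}

\begin{proof}
The ring maps $u^*$ and $v^*$ are surjective on cotangent spaces, and hence surjective by completeness. Their composites are surjective endomorphisms of noetherian rings, so they are injective.
\end{proof}

In particular, a morphism between isomorphic germs is an isomorphism as soon as its differential is invertible. Call $\Phi\colon X\times S\to X$ a \textbf{family of automorphisms} if $\Phi(-,0)$ has invertible differential. In this case $(\Phi,\pr_S)$ is an automorphism of $X\times S$.

For an endomorphism $f$ of $X$, the \textbf{Fitting decomposition} of $df$ is $TX=T_1\oplus T_0$, where $df$ is invertible on $T_1$ and nilpotent on $T_0$.

\begin{lemma}\label{lem: retract}
There is a closed subgerm $X_1\subseteq X$ with $TX_1=T_1$, and a retraction $X\to X_1$ whose differential has kernel $T_0$.
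\end{lemma}

\begin{proof}
Let $(\OO,\mm)$ be the ring of $X$. For each $j$ and all large $N$, the finite-dimensional algebra $\OO/\mm^j$ is the direct sum of the subalgebra $\im(f^*)^N$ and the ideal $\ker(f^*)^N$. Projection onto the first summand is an idempotent algebra endomorphism. The truncation maps commute with $f^*$, so these projections are compatible as $j$ varies. Their limit is an idempotent endomorphism $e$ of $\OO$. Take $X_1$ to be defined by $\ker e$, with the retraction induced by $e$. The statement about tangent spaces is the case $j=2$.
\end{proof}

\subsection{Pinned germs}
A formal germ with ring $(\OO,\mm)$ is \textbf{pinned} if every $k$-derivation of $\OO$ preserves $\mm$. A derivation of a factor extends to a product, so the factors of a pinned germ are pinned.

\begin{lemma}\label{lem: pinned}
Let $X$ be pinned, let $S$ be reduced, and let $\Phi\colon X\times S\to X$ be a family of automorphisms. Then $\Phi(0,-)$ is the constant morphism $0$.
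\end{lemma}

\begin{proof}
A function on a reduced formal germ is zero if it vanishes along every formal arc. We may therefore assume that $S$ has ring $k[[t]]$. The family gives a $k[[t]]$-algebra automorphism $\theta$ of $\OO[[t]]$. For $h\in\OO$, write
\[
\theta^{-1}\partial_t\theta(h)=\sum_{i\geq0}D_i(h)\,t^i.
\]
Each $D_i$ is a $k$-derivation of $\OO$. Since $X$ is pinned, it follows that $\partial_t\theta(h)\in\theta(\mm\OO[[t]])$ for $h\in\mm$.

Let $\epsilon\colon\OO[[t]]\to k[[t]]$ be reduction modulo $\mm$, and let $J\subseteq(t)$ be the ideal generated by $\epsilon\theta(\mm)$. As $\epsilon$ commutes with $\partial_t$, the ideal $J$ is stable under $\partial_t$. In characteristic zero this forces $J=0$, which is the claim.
\end{proof}

\subsection{Splitting}
The next result produces a product decomposition from a binary operation.

\begin{proposition}\label{prop: splitting}
Let $m\colon X\times X\to X$ be a morphism of formal germs. Put $f=m(-,0)$ and $g=m(0,-)$, and assume that $df+dg=\id$. Let $T_1\oplus T_0$ be the Fitting decomposition of $df$.
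\begin{enumerate}[(i)]
\item There is an isomorphism $(r_1,r_0)\colon X\to X_1\times X_0$ inducing the decomposition $T_1\oplus T_0$.
\item If $X$ is reduced and pinned, then $r_0\circ f=0$, and the scheme-theoretic fibres satisfy
\[
f^{-1}(0)\cong X_0,\qquad g^{-1}(0)\cong X_1.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The map $dg=\id-df$ preserves $T_1$ and $T_0$, and is invertible on $T_0$. Let $r_1\colon X\to X_1$ be the retraction attached to $f$ by Lemma~\ref{lem: retract}. The morphism
\[
\Phi\colon X_1\times X\to X_1,\qquad\Phi(a,b)=r_1m(a,b)
\]
is a family of automorphisms. Inverting $(\Phi,\pr_X)$, we obtain a morphism $s\colon X\to X_1$ with $\Phi(s(b),b)=0$. Define an endomorphism of $X$ by $h(b)=m(s(b),b)$, so that
\[
dh=df\circ ds+dg.
\]
Since $r_1\circ h=0$, the left side takes values in $T_0$. The term $df\circ ds$ takes values in $T_1$. Hence $dh$ is the $T_0$-component of $dg$, so it vanishes on $T_1$ and is invertible on $T_0$.

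Applying Lemma~\ref{lem: retract} to $h$ gives a subgerm $X_0\subseteq X$ with tangent space $T_0$, and a retraction $r_0\colon X\to X_0$ whose differential has kernel $T_1$. The morphisms
\[
(r_1,r_0)\colon X\to X_1\times X_0,\qquad m\colon X_1\times X_0\to X
\]
have invertible differentials. Part (i) follows from Lemma~\ref{lem: inverse}.

In the setting of (ii), the factors $X_1$ and $X_0$ are pinned. Apply Lemma~\ref{lem: pinned} to $\Phi$, and to the family of automorphisms
\[
X_0\times X\to X_0,\qquad(b,a)\mapsto r_0m(a,b).
\]
This gives $r_1\circ g=0$ and $r_0\circ f=0$. By (i), the fibre $f^{-1}(0)$ therefore equals $(r_1f)^{-1}(0)$. The morphism $(r_1f,r_0)\colon X\to X_1\times X_0$ has invertible differential, so it is an isomorphism. It identifies this fibre with $X_0$. In the same way, the isomorphism $(r_1,r_0g)$ identifies $g^{-1}(0)$ with $X_1$.
\end{proof}

\subsection{Indecomposable points}
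We return to algebraic varieties. An \textbf{\'etale germ} is a scheme with a closed point, considered up to passing to \'etale neighbourhoods. A morphism of \'etale germs is thus defined on some \'etale neighbourhood of the point, and pointed \'etale morphisms are invertible.

\begin{definition}
A normal variety $X$ is \textbf{decomposable} at a closed point $x$ if some \'etale neighbourhood of $x$ is \'etale over a product of two normal varieties of positive dimension. Otherwise it is \textbf{indecomposable} at $x$.
\end{definition}

Two pointed schemes with isomorphic completions have a common \'etale neighbourhood, by Artin approximation \cite[Corollary 2.6]{Artin}. We use this as follows.

\begin{lemma}\label{lem: artin}
Let $X$ be a normal variety which is indecomposable at $x$. Suppose that its completion at $x$ is isomorphic to $\widehat F\times\widehat G$, for pointed schemes $F$ and $G$. Then $T\widehat F=0$ or $T\widehat G=0$.
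\end{lemma}

\begin{proof}
By Artin approximation, $X$ and $F\times G$ have a common \'etale neighbourhood. So $F\times G$ is normal at the base point. By faithfully flat descent along the projections, $F$ and $G$ are normal at their base points, and after shrinking they are normal varieties. One of them has dimension zero by indecomposability, and is therefore a reduced point.
\end{proof}

\begin{proposition}\label{prop: dichotomy}
Let $X$ be a normal variety which is indecomposable at $x$. Let $m\colon X\times X\to X$ be a morphism of \'etale germs at $(x,x)$ and $x$. Put $f=m(-,x)$ and $g=m(x,-)$, and assume that $df+dg=\id$. Then $df$ is zero or invertible.
\end{proposition}

\begin{proof}
Let $\widehat X$ be the completion, with ring $(\OO,\mm)$.

Suppose first that $\widehat X$ is not pinned. There are then a derivation $D$ and an element $h\in\mm$ with $Dh$ a unit. Since $D(\mm^2)\subseteq\mm$, we can take $h$ in $\OO_{X,x}$. Zariski's lemma states that in this situation $\OO\cong(\OO/h)[[t]]$ \cite[Lemma 4]{Zariski}. Apply Lemma~\ref{lem: artin} to the factors $V(h)$ and $\Aff^1$. We find that $T\widehat X$ is one-dimensional, and the claim is clear.

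Now suppose that $\widehat X$ is pinned. It is reduced, as $X$ is reduced and excellent. By Proposition~\ref{prop: splitting}, it is the product of the completions of $g^{-1}(x)$ and $f^{-1}(x)$, whose tangent spaces are isomorphic to $T_1$ and $T_0$. These fibres are schemes, because $f$ and $g$ are defined on \'etale neighbourhoods of $x$. Lemma~\ref{lem: artin} gives $T_0=0$ or $T_1=0$. In the first case $df$ is invertible. In the second case $r_0$ is an isomorphism, and $r_0\circ f=0$ gives $df=0$.
\end{proof}

\subsection{Exchange}
We can now compare two decompositions at the same point.

\begin{theorem}\label{thm: exchange}
Consider \'etale morphisms
\[
p=(p_1,\ldots,p_r)\colon W\to\prod_{i=1}^rX_i,\qquad q=(q_1,\ldots,q_s)\colon W\to\prod_{j=1}^sY_j
\]
and a closed point $w\in W$. Assume that all factors are normal varieties of positive dimension, indecomposable at the images of $w$. Then $r=s$, and the $Y_j$ can be renumbered so that
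\[
(q_1,\ldots,q_i,p_{i+1},\ldots,p_r)
\]
is \'etale at $w$ for every $0\leq i\leq r$.
\end{theorem}

\begin{proof}
Fix $i$. We first show that $p$ remains \'etale at $w$ when $p_i$ is replaced by a suitable $q_j$.

Work with \'etale germs, so that $p$ and $q$ are isomorphisms. Let $\iota_i\colon X_i\to W$ and $\kappa_j\colon Y_j\to W$ be the inclusions of the factors through the base point, and put
\[
u_j=q_j\iota_i\colon X_i\to Y_j,\qquad v_j=p_i\kappa_j\colon Y_j\to X_i.
\]
For each $j$, define a binary operation on $X_i$ by
\[
m_j(a,b)=p_iq^{-1}\big(u_1(b),\ldots,u_{j-1}(b),u_j(a),u_{j+1}(b),\ldots,u_s(b)\big).
\]
We have $m_j(a,a)=a$, so the two partial differentials of $m_j$ sum to the identity. The first of them is $dv_j\circ du_j$. By Proposition~\ref{prop: dichotomy}, this map is zero or invertible. Exchanging the roles of $p$ and $q$ shows that the same is true of $du_j\circ dv_j$.

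The differential of $q$ splits $TW$ as a direct sum, and so
\[
\sum_{j=1}^sdv_j\circ du_j=\id_{TX_i}.
\]
As $TX_i\neq0$, some $dv_j\circ du_j$ is invertible. Its square is nonzero, so $du_j\circ dv_j$ is nonzero, and hence invertible. Thus $du_j$ and $dv_j$ are invertible, and $\widehat X_i\cong\widehat Y_j$ by Lemma~\ref{lem: inverse}.

Let $p'$ be obtained from $p$ by replacing $p_i$ with $q_j$. With respect to the splitting $TW=\bigoplus_lTX_l$, its differential is block triangular, and its diagonal blocks are $du_j$ and an identity. So $dp'$ is invertible. The completed target of $p'$ is isomorphic to $\widehat W$. By Lemma~\ref{lem: inverse}, $p'$ is an isomorphism on completions, and is therefore \'etale at $w$.

After shrinking $W$, the morphisms $p'$ and $q$ again satisfy the hypotheses. We may thus replace $p_1,\ldots,p_r$ in turn by $q_{j_1},\ldots,q_{j_r}$. The final morphism has surjective differential, so the indices $j_1,\ldots,j_r$ are distinct. Comparing dimensions shows that they exhaust $\{1,\ldots,s\}$.
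\end{proof}

\section{Chart comparisons}\label{sec: charts}

\noindent We set up the induction and prove that product charts prescribe compatible towers.

\subsection{Setup}
From now on towers have labels in $A=\mathbb N\times A_0$, ordered lexicographically. The first entry of a label is its \textbf{stage}.

\begin{definition}\label{def: system}
A \textbf{multiplicative system up to dimension $n$} assigns a tower $\T(X)$ to each normal variety $X$ of dimension at most $n$, subject to the following conditions.
\begin{enumerate}
\item[(T1)] The centres of $\T(X)$ lie over $\Sing X$, its top is smooth, and its labels have stage at most $\dim X$.
\item[(T2)] If $f\colon X'\to X$ is \'etale, then $\T(X')=f^*\T(X)$.
\item[(T3)] If $\dim X+\dim Y\leq n$, then $\T(X\times Y)=\T(X)\boxtimes\T(Y)$.
\end{enumerate}
\end{definition}

For the rest of the section, fix a multiplicative system up to dimension $n-1$ and a normal variety $W$ of dimension $n$. A \textbf{product chart} on $W$ is an \'etale morphism
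\[
p=(p_1,\ldots,p_r)\colon W\to X_1\times\cdots\times X_r,
\]
where $r\geq2$ and the $X_i$ are normal varieties of positive dimension. Each $X_i$ has dimension less than $n$ and each $p_i$ is flat. The chart therefore determines a tower on $W$, namely
\[
\T_p=p_1^*\T(X_1)*\cdots*p_r^*\T(X_r).
\]
By (T1) and Lemma~\ref{lem: product tower}, its top is smooth and its labels have stage less than $n$. Its centres lie over $\Sing W$, since a product is singular wherever one of its factors is.

\subsection{Changing one projection}
We begin with a standard consequence of flatness.

\begin{lemma}\label{lem: fibres}
Let $V\to P$ be a morphism with $P$ reduced. Let $C,C'\subseteq V$ be closed subschemes which are flat over $P$ and have the same scheme-theoretic fibre over every closed point. Then $C=C'$.
\end{lemma}

\begin{proof}
Let $\mathcal J\subseteq\OO_C$ be the ideal of $C\cap C'$. By generic flatness, $C\cap C'$ is flat over a dense open subset $P'\subseteq P$. Over $P'$, the sequence
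\[
0\to\mathcal J\to\OO_C\to\OO_{C\cap C'}\to0
\]
remains exact on fibres. So $\mathcal J$ restricts to zero on every closed fibre over $P'$, and vanishes over $P'$ by Nakayama's lemma. The open set $P'$ is schematically dense because $P$ is reduced. Its preimage in $C$ is schematically dense by flatness. Hence $\mathcal J=0$ and $C\subseteq C'$. The reverse inclusion follows by symmetry.
\end{proof}

\begin{lemma}\label{lem: one projection}
Let $X$ and $Y$ be normal varieties of dimension less than $n$, and let $P$ be reduced. Suppose that
\[
(a,c)\colon W\to X\times P,\qquad(b,c)\colon W\to Y\times P
\]
are \'etale. Then $a^*\T(X)=b^*\T(Y)$.
\end{lemma}

\begin{proof}
We argue by induction through the finitely many labels that occur. Suppose the two towers agree below $\alpha$. They then have the same model
\[
V=W\times_XX_\alpha=W\times_YY_\alpha.
\]
Let $C,C'\subseteq V$ be their centres with label $\alpha$. The scheme $C$ is \'etale over the product of $P$ with a closed subscheme of $X_\alpha$. It is therefore flat over $P$, and similarly for $C'$.

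For a closed point $t\in P$, the fibre $W_t$ is \'etale over both $X$ and $Y$. Condition (T2) for $W_t\to X$ identifies $(V_t,C_t)$ with the model and centre of $\T(W_t)$ at $\alpha$. Condition (T2) for $W_t\to Y$ does the same for $(V_t,C'_t)$. The two identifications of $V_t$ coincide, since a reduced separated scheme birational over $W_t$ has no nontrivial automorphisms over $W_t$. Thus $C_t=C'_t$, and Lemma~\ref{lem: fibres} gives $C=C'$.
\end{proof}

\subsection{Independence of the chart}
Combining this with the exchange theorem gives the comparison we need.

\begin{proposition}\label{prop: independence}
If $p$ and $q$ are product charts on $W$, then $\T_p=\T_q$.
\end{proposition}

\begin{proof}
Fix a closed point $w$. We are free to replace $W$ by an \'etale neighbourhood of $w$.

Suppose that $X_i$ is decomposable at $p_i(w)$, and choose an \'etale neighbourhood $V\to X_i$ which is \'etale over a product $X_i'\times X_i''$. After replacing $W$ by $W\times_{X_i}V$, we obtain a product chart in which $X_i$ has been replaced by $X_i'$ and $X_i''$. By (T2) and (T3), this does not change $\T_p$. A chart has at most $n$ factors, so after finitely many such steps all factors of $p$ and $q$ are indecomposable at the images of $w$.

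Apply Theorem~\ref{thm: exchange}, and shrink $W$ so that all the intermediate morphisms are \'etale. Two consecutive morphisms differ only in the $i$th projection. Lemma~\ref{lem: one projection}, with $P$ the product of the other factors, gives
\[
p_i^*\T(X_i)=q_i^*\T(Y_i)
\]
for each $i$. Taking the join over $i$ proves the proposition.
\end{proof}

\section{Multiplicative resolution}\label{sec: construction}

\noindent We complete the induction and deduce Theorem~X.

\subsection{The inductive step}
The empty towers form a multiplicative system up to dimension zero.

\begin{theorem}\label{thm: extension}
Every multiplicative system up to dimension $n-1$ extends to a multiplicative system up to dimension $n$.
\end{theorem}

\begin{proof}
Let $X$ be a normal variety of dimension $n$. We construct $\T(X)$ in three steps.

\smallskip
\noindent\textbf{Step I: the decomposable locus.} Consider all \'etale morphisms $W\to X$ together with a product chart $p$ on $W$. Let $U(X)\subseteq X$ be the union of their images. This set is open, and is covered by finitely many of the images. For two such pairs $(W,p)$ and $(W',p')$, both charts pull back to product charts on $W\times_XW'$, and their towers agree there by Proposition~\ref{prop: independence}. By descent, there is a unique tower $\T^\circ(X)$ on $U(X)$ whose pullback to every $(W,p)$ is $\T_p$. Its top is smooth, its centres lie over $\Sing X$, and its labels have stage less than $n$.

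\smallskip
\noindent\textbf{Step II: closure.} Form the closure of $\T^\circ(X)$ over $X$, and let $\widetilde X$ be its top. The centres still lie over the closed set $\Sing X$. The reduced scheme $\widetilde X$ is smooth at all points lying over $U(X)$ or over the smooth locus of $X$.

\smallskip
\noindent\textbf{Step III: the remaining singularities.} Append the tower $\Hir(\widetilde X)$, replacing each label $\alpha\in A_0$ by $(n,\alpha)$. The labels remain increasing. Define $\T(X)$ to be the resulting tower.

\smallskip
Condition (T1) holds by construction.

For (T2), let $f\colon X'\to X$ be \'etale. A pair $(W,p)$ over $X'$ is also one over $X$, and a pair over $X$ pulls back to one over $X'$. Hence $U(X')=f^{-1}U(X)$ and $\T^\circ(X')=f^*\T^\circ(X)$. Closure commutes with \'etale pullback, so $\widetilde{X'}=X'\times_X\widetilde X$. This is \'etale over $\widetilde X$, and Lemma~\ref{lem: labels} shows that Step~III is compatible as well.

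For (T3), let $X=Y\times Y'$. If one factor has dimension zero, the claim follows from (T2). Otherwise the identity of $X$ is a product chart. Then $U(X)=X$ and $\T^\circ(X)=\T(Y)\boxtimes\T(Y')$. Step~II changes nothing, and Step~III adds nothing because $\widetilde X$ is smooth.
\end{proof}

\subsection{Proof of Theorem X}\label{sec: conclusion}
First let $k$ be algebraically closed. Theorem~\ref{thm: extension} gives towers $\T(X)$ on all normal varieties, satisfying (T1)--(T3). A smooth morphism $X'\to X$ factors, locally on $X'$, through an \'etale morphism to $X\times\Aff^r$. The tower $\T(\Aff^r)$ is empty by (T1). So (T2) and (T3) show that the towers commute with smooth pullback.

Next let $k$ be arbitrary, with algebraic closure $\bar k$. For $\sigma\in\operatorname{Gal}(\bar k/k)$ and a reduced $\bar k$-scheme $X$, the conjugate $X^\sigma$ is isomorphic to $X$ as an abstract scheme. By Lemma~\ref{lem: labels}, this isomorphism identifies the labelled towers $\Hir(X^\sigma)$ and $\Hir(X)$. Conjugation also preserves product charts and the operations of Section~\ref{sec: operations}. By induction on dimension, it identifies $\T(X^\sigma)$ with $\T(X)$ whenever $X$ is a normal variety.

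For a normal variety $X$ over $k$, the centres of $\T(X_{\bar k})$ are therefore Galois invariant. They descend, one after another, to a tower $\T(X)$. Condition (T1), and compatibility with smooth morphisms and products, can all be checked over $\bar k$.

Finally let $X$ be any reduced scheme over $k$. Its normalisation is a finite disjoint union of normal varieties. Define $\R(X)$ to be the disjoint union of the tops of their towers. The morphism $\R(X)\to X$ is a composite of blowups and a finite morphism, so it is projective. By (T1) it is a resolution. In characteristic zero, normalisation commutes with smooth base change and with products. Together with Lemma~\ref{lem: product tower}, this shows that $\R$ is functorial and multiplicative. \qed

\begin{remark}
An isolated singular point of a normal variety is indecomposable. If $X$ is normal with isolated singularities, the tower $\T^\circ(X)$ is therefore empty, and $\R(X)$ is the classical resolution of Theorem~\ref{thm: classical}.
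\end{remark}

\begin{remark}\label{rem: minimal}
The induction can be started in dimension two instead. Over an algebraically closed field, let $x$ be a singular point of a normal surface and let $\pi$ be the minimal resolution. There is a unique $\mathbb Q$-divisor $Z$ supported over $x$ which has degree $-1$ on every exceptional curve over $x$. It is effective, and $-Z$ is relatively ample near $x$. Let $N$ be the least positive integer for which $NZ$ is integral and the blowup of $\pi_*\OO(-NZ)$ equals $\pi$ near $x$.

This ideal depends only on the \'etale germ at $x$, and is compatible with Galois conjugation. Blow up these ideals at all singular points, using one fixed label of stage two. Products of normal curves are smooth, so this defines a multiplicative system up to dimension two. The resulting $\R$ is the minimal resolution on every surface.
\end{remark}

\section{Obstructions}\label{sec: obstructions}

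\noindent We prove Theorem~Z. Let $\R$ be any multiplicative functorial resolution. Both examples are built from the normal surface
\[
S=\{x^2+y^3+z^5=0\}\subseteq\Aff^3,
\]
whose only singular point is the origin $o$. Let $E\subseteq\R(S)$ be the reduced fibre over $o$.

\subsection{Smooth centres}
Consider a nonconstant formal arc in $S$ centred at $o$, along which $x,y,z$ have orders $i,j,l$. The least of $2i,3j,5l$ is attained at least twice, so it is at least $6$. Hence $i,j,l\geq2$, and the arc has zero tangent vector. The same then holds for arcs in $X=S\times S$ centred at $(o,o)$. It follows that no smooth subvariety of $X$ of positive dimension passes through $(o,o)$.

Suppose that $\R(X)\to X$ is a composite of blowups whose centres have smooth support. Since $(o,o)$ is singular, some centre meets the fibre over it. Take the first such centre. The earlier blowups are isomorphisms near $(o,o)$, so near this point the centre is supported at $(o,o)$ alone. Its inverse image in $\R(X)$ is a Cartier divisor. Hence the fibre of $\R(X)$ over $(o,o)$ has codimension one.

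But $\R(X)=\R(S)\times\R(S)$, and this fibre is $E\times E$, which has codimension at least two. This contradiction proves Theorem~Z(i). \qed

\subsection{Normal crossings}
If $E$ is not a normal crossings divisor, then $S$ itself proves Theorem~Z(ii). We therefore assume that it is one, and choose a smooth point $e\in E$. Let
\[
X=(S\times S\times\Aff^1)/\tau,\qquad\tau(s_1,s_2,u)=(s_2,s_1,-u).
\]
This is a normal fivefold, with a function $t=u^2$. Let $\Delta\subseteq\R(X)$ be the reduced preimage of $\Sing X$, and let $\nu\colon\Delta^\nu\to\Delta$ be its normalisation.

The quotient map is \'etale over $t\neq0$. By functoriality and multiplicativity, the part of $\R(X)$ over this open set is
\[
\big(\R(S)\times\R(S)\times\Gm\big)/\tau,
\]
and $\Delta$ pulls back to $\big((E\times\R(S))\cup(\R(S)\times E)\big)\times\Gm$. Along the curve $C'=\{(e,e)\}\times\Gm$, this divisor has two smooth branches, which $\tau$ exchanges. Put $C=C'/\tau$, a copy of $\Gm$ with coordinate $t$. Normalisation commutes with \'etale base change, so $\nu^{-1}(C)\to C$ is the double cover $t=u^2$.

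Consider the point $\eta\colon\Spec k((t))\to C\subseteq\R(X)$. The fibre of $\nu$ over $\eta$ is $\Spec k((\sqrt t))$, so $\eta$ does not lift to $\Delta^\nu$. The image of $\eta$ in $X$ lies on the line $(\{(o,o)\}\times\Aff^1)/\tau$, and extends over $t=0$. By properness, $\eta$ extends to a morphism $\Spec k[[t]]\to\R(X)$.

Suppose that $\Delta$ is a normal crossings divisor. Choose an \'etale neighbourhood of the image of the closed point, on which $\Delta$ is a union of smooth divisors. The morphism from $\Spec k[[t]]$ lifts to this neighbourhood, because $k[[t]]$ is strictly henselian. There $\Delta^\nu$ is the disjoint union of the smooth components, and $\eta$ lies on one of them. So $\eta$ lifts to $\Delta^\nu$. This contradiction proves Theorem~Z(ii). \qed

\section{Families from products}\label{sec: families}

\noindent We finish with the proof of Corollary~Y, stating its local hypotheses precisely as we go.

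\begin{proof}[Proof of Corollary Y]
In (i), the hypothesis is that $X$ has an \'etale cover by schemes $W$, each with an \'etale $B$-morphism to a product $B\times F$. The composite
\[
\R(W)\to\R(B\times F)=\R(B)\times\R(F)\to\R(B)
\]
is smooth. The morphism $f$ is flat, so the preimage of the smooth locus of $B$ is dense in every scheme \'etale over $\R(X)$. Since $\R(B)\to B$ is separated, a lift of $f$ on such a scheme is unique. The morphisms $\R(W)\to\R(B)$ therefore agree on overlaps. They descend along the \'etale cover $\{\R(W)\to\R(X)\}$ to the required smooth morphism.

In (ii), the hypothesis is that, in local \'etale coordinates $B\to\Aff^d$, the scheme $X$ has an \'etale cover by schemes $W$ with \'etale $\Aff^d$-morphisms
\[
W\to X_1\times\cdots\times X_d,
\]
where each $X_i$ is reduced and flat over $\Aff^1$. Every component of $\R(X_i)$ dominates $\Aff^1$, so $\R(X_i)\to\Aff^1$ is flat. The scheme $\R(W)$ is \'etale over $\prod_i\R(X_i)$, and hence flat over $\Aff^d$. Since the coordinates are \'etale, it is flat over $B$.

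For (iii), addition of cycles $\Sym^aY\times\Sym^bY\to\Sym^{a+b}Y$ is \'etale on the locus of disjoint pairs. Over that locus, functoriality identifies the pullback of $\R(\Sym^{a+b}Y)$ with $\R(\Sym^aY\times\Sym^bY)$. Multiplicativity gives the result.
\end{proof}

\end{document}
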